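\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ma}{\mathfrak{m}}
\newcommand{\cp}{\mathfrak{c}}
\newcommand{\iso}{\mathrm{iso}}
\newcommand{\ADM}{\mathrm{ADM}}
\newcommand{\Sc}{\mathrm{R}}
\newcommand{\Di}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title[Finite isocapacitary mass and asymptotic flatness]{Finite Isocapacitary Mass Forces Asymptotic Flatness in 3-Manifolds with Nonnegative Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

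\begin{abstract}
We study complete orientable one-ended $3$-manifolds with nonnegative scalar curvature, compact minimal boundary and finite second Betti number, imposing no condition on the metric at infinity. We prove that Huisken's isoperimetric mass coincides with the $p$-isocapacitary mass for $1<p\leq 2$, and that this range is optimal. The common value satisfies the sharp Riemannian Penrose inequality, with rigidity, for any number of black holes. When it is finite, the manifold is a smooth limit of asymptotically flat manifolds whose ADM masses converge to it, and is itself asymptotically flat outside a set of finite volume, perimeter and capacity.
\end{abstract}

\maketitle

\section{Introduction}

Huisken~\cite{Hui} proposed to read the total mass of a $3$-manifold from the amount by which its large regions violate the Euclidean isoperimetric inequality. His \emph{isoperimetric mass} is
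\[
 \ma_\iso=\sup_{(\Omega_j)}\limsup_{j\to+\infty}\frac{2}{|\partial\Omega_j|}\bigg(|\Omega_j|-\frac{|\partial\Omega_j|^{3/2}}{6\sqrt\pi}\bigg),
\]
where $(\Omega_j)$ ranges over all exhaustions. Jauregui~\cite{Jau} replaced the perimeter with the harmonic capacity, and Benatti, Fogagnolo and Mazzieri~\cite{BFM23} placed both notions in a one-parameter family. On asymptotically flat manifolds with nonnegative scalar curvature these quantities recover the ADM mass \cite{BFM23,BFM25,CESY,JL}. Their appeal is that they need no chart at infinity, so they make sense on every noncompact manifold. This raises three questions. Do they obey the Penrose inequality in that generality? Do they agree with each other? What does their finiteness say about the geometry of the end? We answer the three questions here.

\emph{In the whole paper, $(M,g)$ is a smooth, connected, orientable, complete, noncompact Riemannian $3$-manifold with one end and with compact, possibly empty boundary.} A \emph{region} is a compact set $\Omega$ with smooth boundary, not necessarily connected, that contains a neighbourhood of $\partial M$. We do not count $\partial M$ as a part of $\partial\Omega$. For $1<p<3$, the $p$-capacity of a compact set $K$ is
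\[
 \cp_p(K)=\inf\bigg\{\frac1{4\pi}\Big(\frac{p-1}{3-p}\Big)^{p-1}\int_M|\nabla v|^p\ :\ v\in C_c^\infty(M),\ v\geq1\text{ on }K\bigg\}.
\]

\begin{Definition}[$p$-isocapacitary mass~\cite{BFM23}]
Let $r_1(\Omega)=\sqrt{|\partial\Omega|/4\pi}$, and let $r_p(\Omega)=\cp_p(\Omega)^{1/(3-p)}$ for $1<p<3$. The $p$-isocapacitary mass of $(M,g)$ is
\[
 \ma^{(p)}_\iso=\sup_{(\Omega_j)}\limsup_{j\to+\infty}\frac{|\Omega_j|-\frac{4\pi}3r_p(\Omega_j)^3}{2p\pi\, r_p(\Omega_j)^2}\in[-\infty,+\infty],
\]
where $(\Omega_j)$ ranges over all exhaustions by regions, and the quotient is $+\infty$ if $r_p(\Omega_j)=0$. In particular, $\ma^{(1)}_\iso=\ma_\iso$.
\end{Definition}

We call $(M,g)$ \emph{admissible} if its scalar curvature $\Sc$ is nonnegative, $\partial M$ is minimal, and the second Betti number of $M$ is finite. The last condition is weaker than the hypothesis $H_2(M,\partial M;\mathbb Z)=\{0\}$ of~\cite{BFM23}. A closed embedded surface \emph{encloses} $\partial M$ if, together with $\partial M$, it bounds a compact set. It is allowed to share components with $\partial M$. The boundary is \emph{outermost} if no other minimal surface encloses it.

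\begin{Theorem}[Penrose inequality without asymptotic assumptions]\label{thm:penrose}
Let $(M,g)$ be admissible and $1\leq p\leq2$. Then $\ma^{(p)}_\iso\geq0$, with equality if and only if $(M,g)$ is flat $\R^3$. If $\partial M\neq\varnothing$, then
\begin{equation}\label{eq:masscap}
 \cp_2(\partial M)\leq\ma^{(p)}_\iso .
\end{equation}
If moreover $\partial M$ is outermost, with any number of components, then
\begin{equation}\label{eq:penrose}
 \sqrt{\frac{|\partial M|}{16\pi}}\leq\ma^{(p)}_\iso .
\end{equation}
Equality holds in either inequality if and only if $(M,g)$ is a Schwarzschild exterior
$\big(\{|x|\geq m/2\},(1+\frac m{2|x|})^4g_{\R^3}\big)$ with $m>0$.
\end{Theorem}

For the ADM mass of an asymptotically flat manifold, both inequalities are due to Bray~\cite{Bray}, and \eqref{eq:penrose} for one component to Huisken and Ilmanen~\cite{HI}. The known results beyond asymptotic flatness rely on Geroch-type monotonicity formulas. They therefore need a proper level set flow, and they see one component of the horizon at a time. In~\cite{BFM25}, the isoperimetric mass is bounded below by $\sqrt{|S|/16\pi}$ for each component $S$ of $\partial M$, provided a proper weak inverse mean curvature flow exists. This is the case under a Euclidean isoperimetric inequality~\cite{Xu}. Under that inequality, Fogagnolo, Gatti and Pluda~\cite{FGP} treat continuous metrics with a connected horizon. In~\cite{BFM23}, a nonsharp bound for $\cp_p(\partial M)$ is obtained for a connected horizon, assuming that the $p$-capacitary potential vanishes at infinity and satisfies an integral gradient estimate.

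In~\cite{BFM23} it is also conjectured that the masses still agree in situations where the ADM mass is not defined. Benatti~\cite{Ben} confirmed this for all $1\leq p<3$ when $M$ satisfies a Euclidean isoperimetric inequality and has no closed minimal surface in its interior. Under $C^0$ decay of the metric, they also agree with the mass of Mazurowski and Yao \cite{BF,MY}. Our second result finds the exact range of $p$ in which no such hypothesis is needed.

\begin{Theorem}[equivalence of the masses]\label{thm:equiv}
If $(M,g)$ is admissible, then
\[
 \ma^{(p)}_\iso=\ma_\iso\in[0,+\infty]\qquad\text{for all }1\leq p\leq2 .
\]
On the other hand, there is an admissible metric on $\R^3$ with $\ma_\iso=+\infty$ and $\ma^{(p)}_\iso<+\infty$ for all $2<p<3$.
\end{Theorem}

Both theorems come from a description of the manifolds of finite mass, which is our main result. It says that a form of asymptotic flatness follows from finiteness of the mass.

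\begin{Theorem}[finite mass forces asymptotic flatness]\label{thm:structure}
Let $(M,g)$ be admissible, with $\ma^{(p)}_\iso<+\infty$ for some $1\leq p\leq2$.
\begin{enumerate}
\item There are open sets $M_j\subseteq M$, eventually containing any compact set, and complete asymptotically flat metrics $g_j$ on $M_j$, with nonnegative scalar curvature and minimal boundary, such that $g_j\to g$ smoothly on compact sets and $\ma_\ADM(g_j)\to\ma_\iso$.
\item There are a closed set $Z\subset M$ of finite volume, perimeter and $2$-capacity, and a harmonic chart $x\colon M\sm Z\to\R^3$ whose image has complement of finite volume, with the following properties. Along every sequence in $M\sm Z$ that diverges in $M$, we have $|x|\to+\infty$ and $g_{ab}\to\delta_{ab}$. Moreover, for a universal constant $C$,
\[
 \int_{M\sm Z}\big(|\partial g|^2+\Sc\big)\leq C\ma_\iso .
\]
\end{enumerate}
\end{Theorem}

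The condition $\partial g\in L^2$ is the integral counterpart of the usual decay rate $\tau>1/2$. Thus (2) is a scalar curvature analogue of the construction of coordinates at infinity by Bando, Kasue and Nakajima~\cite{BKN}.

These statements cannot be improved in three respects. The set $Z$ cannot be taken compact, see Appendix~\ref{app:examples}. A topological hypothesis is needed: a connected sum of four copies of $\Sp^1\times\Sp^2$ has a covering whose deck group is a genus two surface group, and this covering has one end, a metric with $\Sc>0$ and a linear isoperimetric inequality, so that $\ma_\iso=-\infty$. Finally, for $n\geq4$ the product of $\mathbb H^{n-2}$ with a small $\Sp^2$ has the same three properties, so the phenomenon is specific to dimension three.

The proof goes as follows. Let $G$ be a Green potential of $M$. In $\R^3$, the metric $G^2g$ is a round cylinder. We minimise area in a metric $P(G)^2g$, where $P$ is modelled on a Schwarzschild space whose mass parameter varies slowly with the scale. Finiteness of $\ma^{(2)}_\iso$ provides a competitor of area less than $4\pi$. The stability inequality and the flux of $G$ almost give the opposite bound. As a result, the minimiser is a sphere of some large radius $r$ that is round up to an error $o(r^{-1/2})$. This is just enough to attach an asymptotically flat end to it, at a cost $o(1)$ in mass.

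Several of the ingredients have a history. Green functions were used to study scalar curvature in \cite{AMO,MW}. Chodosh and Li~\cite{ChL} combined a cylindrical conformal change with Gromov's $\mu$-bubbles~\cite{Gro} in their work on stable minimal hypersurfaces. Extensions of boundary data that are nearly round in strong norms are constructed, for instance, in~\cite{Wiy}. The idea of discarding the set where harmonic coordinates fail to be almost isometric is due to Dong and Song~\cite{DS}. Bray's theorem is used in the proof, and is not reproved.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} contains the potential theory we need and the results we quote. We find the almost round spheres in Section~\ref{sec:spheres} and attach the new ends in Section~\ref{sec:glue}. Section~\ref{sec:equiv} compares the masses. Sections~\ref{sec:penrose} and~\ref{sec:chart} conclude the proofs of Theorems~\ref{thm:penrose} and~\ref{thm:structure}. Appendix~\ref{app:stable} concerns stable minimal surfaces of finite area, and Appendix~\ref{app:examples} gives the examples.

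\section{Preliminaries in potential theory}\label{sec:prelim}

\subsection{Monotonicity in the exponent}
If $M$ has finite volume, all the masses are $+\infty$, as one sees by cutting off with the distance function. Otherwise, let $\rho(\Omega)=(3|\Omega|/4\pi)^{1/3}$. The quotient in the definition of $\ma_\iso^{(p)}$ is $2(\rho^3-r_p^3)/(3pr_p^2)$. It is decreasing in $r_p$, and it takes a given value $\mu$ at $r_p=\rho-p\mu/2+O(1/\rho)$. Hence
\begin{equation}\label{eq:radii}
 \ma^{(p)}_\iso=\frac2p\,\inf_{K\text{ compact}}\ \sup_{\Omega\supseteq K}\big(\rho(\Omega)-r_p(\Omega)\big).
\end{equation}
The next lemma needs no curvature assumption. The comparison with $p=1$ appears in \cite{Ben,BFM23}, and the level set method is that of Maz'ya~\cite{Maz}.

\begin{Lemma}\label{lem:mono}
The function $p\mapsto\ma^{(p)}_\iso$ is nonincreasing on $[1,3)$.
\end{Lemma}

\begin{proof}
Let $1\leq p<q<3$ and $\ma^{(p)}_\iso<\mu<+\infty$. For $1<s<3$, write $s'=s/(s-1)$ and define the resistance $\mathcal R_s(\Omega)=(\inf\int|\nabla v|^s)^{-1/(s-1)}$, the infimum being the one that defines $\cp_s(\Omega)$. It equals the resistance of a Euclidean ball of radius $r_s(\Omega)$. Set $I(V)=4\pi(\rho^2-\mu\rho)$ for $V=4\pi\rho^3/3$. Expanding the integrand shows that $\int_V^\infty I^{-s'}$ is the resistance of a Euclidean ball of radius $\rho-s\mu/2+O(1/\rho)$. By~\eqref{eq:radii}, there is a region $K$ such that $I$ is positive and increasing on $[|K|,+\infty)$, and every region $\Omega\supseteq K$ satisfies
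\begin{equation}\label{eq:resist}
 \mathcal R_p(\Omega)\leq\int_{|\Omega|}^\infty I^{-p'}\quad\text{if }p>1,\qquad |\partial\Omega|\geq I(|\Omega|)\quad\text{if }p=1 .
\end{equation}
By~\eqref{eq:radii} again, it suffices to prove the first inequality with $q$ in place of $p$.

We may test with functions $v=\min\{1,\max\{0,\tilde v\}\}$, where $\tilde v$ is smooth, exceeds $1$ on $\Omega$, is negative outside a compact set and has finitely many critical points in $\{0\leq\tilde v\leq1\}$. Label the level sets by the volume $V=|\{\tilde v\geq t\}|\in[V_1,V_0]$, where $V_1\geq|\Omega|$, and put
\[
 \alpha_s(V)=\Big(\int_{\{v=t\}}|\nabla v|^{s-1}\Big)^{\frac1s}\Big(\int_{\{v=t\}}|\nabla v|^{-1}\Big)^{1-\frac1s},
\]
with $\alpha_s=+\infty$ for $V>V_0$. Then $\alpha_1$ is the area of the level set, and $\alpha_s$ is nondecreasing in $s$ by H\"older's inequality. Minimising the energy among the functions of $v$ gives
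\[
 \Big(\int|\nabla v|^q\Big)^{-\frac1{q-1}}\leq\int_{V_1}^\infty\alpha_q^{-q'},\qquad
 \int_V^\infty\alpha_p^{-p'}\leq\mathcal R_p(\{v\geq t\})\quad(p>1).
\]
If $p=1$, then $\alpha_q\geq\alpha_1\geq I$ and we are done. If $p>1$, let $k=\alpha_q^{-p'}$, $k_0=I^{-p'}$ and $\theta=q'/p'\in(0,1)$. By~\eqref{eq:resist}, $\int_V^\infty k\leq\int_V^\infty k_0$ for all $V\geq V_1$. As $k_0^{\theta-1}$ is positive and increasing, Fubini's theorem gives $\int_{V_1}^\infty k_0^{\theta-1}k\leq\int_{V_1}^\infty k_0^\theta$. Since $k^\theta\leq(1-\theta)k_0^\theta+\theta k_0^{\theta-1}k$, we conclude that $\int_{V_1}^\infty\alpha_q^{-q'}\leq\int_{V_1}^\infty I^{-q'}$.
\end{proof}

If $\ma^{(2)}_\iso=+\infty$, the assertions of our theorems about admissible manifolds follow from Lemma~\ref{lem:mono}. Therefore, \emph{until the end of Section~\ref{sec:chart}, we assume that $(M,g)$ is admissible and that}
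\[
 \ma:=\ma^{(2)}_\iso<+\infty .
\]
The value $\ma=-\infty$ is not excluded yet.

\subsection{Separating surfaces and the Green potential}

\begin{Lemma}\label{lem:top}
There is a connected region $K_0$ such that every closed connected two-sided surface $S\subset M\sm K_0$ bounds a compact connected set $W_S$ with connected complement. The set $W_S$ either contains $K_0$ or is disjoint from it. If a region $E$ contains $K_0$ in its interior, then $W_S\supseteq K_0$ for some component $S$ of $\partial E$.
\end{Lemma}

\begin{proof}
Suppose that there are nonseparating surfaces outside every compact set. Choose inductively such surfaces $S_i$ and loops $\gamma_i$, so that $\gamma_i$ crosses $S_i$ once and $S_i$ misses $\gamma_1,\dots,\gamma_{i-1}$. The intersection matrix is triangular, so the $S_i$ are linearly independent in $H_2(M;\R)$, a contradiction. Hence, for $K_0$ large, $M\sm S$ has two components, and exactly one is bounded because $M$ has one end. For the last claim, observe that $\mathbf 1_E\equiv\sum_S\mathbf 1_{W_S}$ modulo $2$ away from $\partial E$.
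\end{proof}

By~\eqref{eq:radii}, for every $\mu>\ma$ we have
\begin{equation}\label{eq:isocap}
 \rho(\Omega)\leq\cp_2(\Omega)+\mu
\end{equation}
for all regions containing a suitable compact set. In particular, $M$ is nonparabolic and $\cp_2(K)\to+\infty$ as $K$ exhausts $M$. Let $\Di=\Di(M)$ be the completion of $C_c^\infty(M)$ with respect to the \emph{energy} $\int|\nabla f|^2$. No condition is imposed on $\partial M$. This space embeds in $W^{1,2}_{\rm loc}$, contains $W^{1,2}(M)$, is stable under truncations, and contains no nonzero constant. Moreover,
\begin{equation}\label{eq:finvol}
 |\{f>t\}|<+\infty\qquad\text{for all }f\in\Di\text{ and }t>0 .
\end{equation}
Indeed, for $f\in C^\infty_c(M)$, inequality~\eqref{eq:isocap} and the subadditivity of $\cp_2$ bound this volume in terms of $t$ and the energy of $f$. Fatou's lemma gives the general case.

Fix a smooth $\Theta\geq0$ supported in $K_0\sm\partial M$, with $\int\Theta=4\pi$. Define $G\in\Di$ by
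\begin{equation}\label{eq:green}
 \int_M\langle\nabla G,\nabla f\rangle=\int_M\Theta f\qquad\text{for all }f\in\Di .
\end{equation}
Then $G$ is smooth, solves $-\Delta G=\Theta$ with Neumann boundary condition, and satisfies $0<G\leq\max_{K_0}G$. We do not need to know whether $G$ vanishes at infinity. For every region $\Omega\supseteq K_0$ with outer normal $\nu$, the divergence theorem and~\eqref{eq:green} with $f=G$ give
\begin{equation}\label{eq:flux}
 -\int_{\partial\Omega}\partial_\nu G\,d\sigma=4\pi,\qquad-\int_{\partial\Omega}G\,\partial_\nu G\,d\sigma=\int_{M\sm\Omega}|\nabla G|^2 .
\end{equation}

\begin{Lemma}\label{lem:competitor}
Let $\mu'>\ma$. There are arbitrarily large $s$ for which $E_s=\{G>1/s\}$ has finite volume and smooth boundary of area at most $4\pi s(s+\mu')$.
\end{Lemma}

\begin{proof}
Testing~\eqref{eq:green} with $\min\{G,t\}$ gives $\int_{\{G<t\}}|\nabla G|^2=4\pi t$ for small $t$. So, for large $s$, the compact subsets of $E_s$ have capacity at most $s$. Fix $\mu''\in(\ma,\mu')$. By~\eqref{eq:isocap}, $V(s)=|E_s|\leq\frac{4\pi}3(s+\mu'')^3$ for large $s$. As $V$ is monotone, the inequality $V'(s)\leq4\pi(s+\mu')^2$ holds on a subset of positive measure of every half-line. For almost every large $s$, the level set is regular and the coarea formula yields
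\[
 |\partial E_s|^2\leq\int_{\partial E_s}|\nabla G|\int_{\partial E_s}|\nabla G|^{-1}\leq4\pi s^2V'(s).\qedhere
\]
\end{proof}

\subsection{Known results on asymptotically flat manifolds}\label{sec:known}
We say that a metric is \emph{harmonically flat} if, outside a compact set, it is $\psi^4g_{\R^3}$ on the complement of a ball, with $\psi$ harmonic and tending to a positive constant. Let $N$ be a complete, orientable, one-ended, harmonically flat $3$-manifold with compact boundary, $\Sc\geq0$ and ADM mass $m$. We use the following facts.

\begin{itemize}
\item[(A)] \cite{Bray,SY} If a minimal surface $S$ encloses $\partial N$ and bounds the compact set $W$, then $m\geq\cp_2(W)$. If $S$ is also outward minimising, then $m\geq\sqrt{|S|/16\pi}$. The case $S=\varnothing$ is the positive mass theorem.

\item[(B)] \cite[Lemma~4.1, Theorem~6.1, Lemma~7.4]{HI} Let $\partial N$ be minimal. There is a compact set $T\supseteq\partial N$, the \emph{trapped region}, such that the metric completion $N^{\rm ext}$ of $N\sm T$ is diffeomorphic to $\R^3$ minus finitely many open balls, and $\partial N^{\rm ext}$ is minimal and outward minimising. If a surface of class $C^{1,\alpha}\cap W^{2,2}$ in $N^{\rm ext}$ encloses $\partial N^{\rm ext}$ and is outward minimising, then each of its components $S$ (being itself outward minimising) satisfies
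\[
 \sqrt{\frac{|S|}{16\pi}}\Big(1-\frac1{16\pi}\int_SH^2\Big)\leq m .
\]

\item[(C)] \cite{BKKS} On $N^{\rm ext}$ there are harmonic functions $x^1,x^2,x^3$ with Neumann boundary condition, forming an asymptotically flat chart near infinity, such that
\[
 \int_{N^{\rm ext}}\frac{|\nabla^2x^a|^2}{|\nabla x^a|}+\Sc|\nabla x^a|\leq16\pi m .
\]

\item[(D)] \cite{PT,Wit} If $\partial N=\varnothing$, there is a spinor $\Psi$ with $|\Psi|\to1$ at infinity and $\int|\nabla\Psi|^2\leq4\pi m$.

\item[(E)] \cite{Miao}, and \cite{MM} in the presence of a boundary. Suppose that $\partial N$ is minimal, and that the metric has a corner along a closed separating surface $\Sigma$. By this we mean that it is smooth up to $\Sigma$ from both sides, and that the two sides induce the same metric and the same mean curvature on $\Sigma$. Then it is a limit of smooth harmonically flat metrics with $\Sc\geq0$ and minimal boundary. The convergence is uniform on $N$ and smooth on compact subsets of $N\sm\Sigma$, and the masses converge to $m$.
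\end{itemize}

\section{Almost round spheres at infinity}\label{sec:spheres}

Let $g_0$ and $\sigma_0$ be the metric and the measure of the unit sphere. All norms of functions on $\Sp^2$ refer to them. The aim of this section is the following statement.

\begin{Proposition}\label{prop:spheres}
Let $\mu>\ma$ be real, and let $K\supseteq K_0$ be a connected region. There is $C>0$ such that the following holds for all small $\delta>0$. There are a sphere $\Sigma\subset M\sm K$ with $W_\Sigma\supseteq K$, a number $r\geq(C\delta)^{-1}$, and an identification of $\Sigma$ with $\Sp^2$ for which $g|_\Sigma=r^2e^{2u}g_0$. If $H$ is the mean curvature of $\Sigma$ and $b=\frac12re^uH-1$, then
\begin{enumerate}
\item $\|e^{u/2}-1\|_{H^{1/2}}^2+\|b\|^2_{L^2}\leq C\delta/r$,
\item $\int b\,d\sigma_0\geq-4\pi(\mu+C\delta)/r$,
\item the measure $-\partial_\nu G\,d\sigma-d\sigma_0$ has total variation at most $C\delta$.
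\end{enumerate}
\end{Proposition}

\subsection{A quantitative uniformisation lemma}

\begin{Lemma}\label{lem:unif}
There are $\eps_0,C>0$ with the following property. Let $(\Sigma,\gamma)$ be a closed connected orientable surface with Gauss curvature $\kappa$. Suppose that a Lipschitz function $Q$ and a number $0<\eps\leq\eps_0$ satisfy
\[
 -\Delta+\kappa-Q\geq0,\qquad\int_\Sigma Q\geq4\pi-\eps,\qquad\int_\Sigma|Q-1|\leq\sqrt\eps .
\]
Then $\Sigma$ can be identified with $\Sp^2$ so that $\gamma=e^{2w}g_0$ and
\[
 \|w\|_{W^{1,7/4}}\leq C\sqrt\eps,\qquad\|e^{|w|}\|_{L^4}\leq C,\qquad\operatorname{diam}(\Sigma,\gamma)\leq C .
\]
\end{Lemma}

\begin{proof}
Testing with a constant gives $\int\kappa>0$, so $\Sigma$ is a sphere. Let $e^f$ be a first eigenfunction of $-\Delta+\kappa-Q$, with eigenvalue $\lambda\geq0$. Then $\kappa-\Delta f=Q+\lambda+|\nabla f|^2$, and integration gives $\int(\lambda+|\nabla f|^2)\leq\eps$. Thus, in any conformal parametrisation $\gamma=e^{2w}g_0$,
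\begin{equation}\label{eq:liouville}
 -\Delta_0(w+f)=e^{2w}-1+E,\qquad\|E\|_{L^1}\leq2\sqrt\eps,\qquad\|\nabla f\|_{L^2}\leq\sqrt\eps .
\end{equation}
We normalise $f$ by $\int f\,d\sigma_0=0$. By the Moser--Trudinger inequality, $e^{|f|}$ is bounded in every $L^s$, $s<+\infty$. By Hersch's lemma~\cite{Her}, there is a \emph{balanced} parametrisation, that is, one with $\int xe^{2w}d\sigma_0=0$, where $x$ is the position vector of $\Sp^2$.

\emph{Step 1.} We claim that along any sequence with $\eps\to0$, up to a subsequence, the balanced parametrisations have $w\to0$ in $L^4$ and $e^{|w|}$ bounded in $L^4$.

Consider arbitrary parametrisations first. Let $\bar w$ be the mean of $w$, and $y=w+f-\bar w$. By~\eqref{eq:liouville}, up to a subsequence, $e^{2w}\sigma_0$ converges weakly to a measure $\omega$ of mass $4\pi$. Moreover, $y\to y_\infty$ in every $L^s$, with $-\Delta_0y_\infty=\omega-1$. By the Brezis--Merle inequality \cite[Theorem~1]{BM}, $e^{t|y|}$ is bounded in $L^1$ near any point $z$ with $t\,\omega(\{z\})<4\pi$.

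Identify $\Sp^2$ with $\mathbb C\cup\{\infty\}$. After a dilation and a translation, we may assume that every unit disc of $\mathbb C$ has $\gamma$-area at most $\pi$, with equality for the one centred at the origin. Then the atoms of $\omega$ in $\mathbb C$ have mass at most $\pi$. Hence $e^{3|y|}$ is bounded in $L^1_{\rm loc}(\mathbb C)$, and $e^{2(w-\bar w)}=e^{2y-2f}\to e^{2y_\infty}$ in $L^{5/4}_{\rm loc}(\mathbb C)$. The normalisation forces $\bar w$ to have a finite limit. By~\eqref{eq:liouville}, the limit of $w$ defines a smooth conformal metric on $\mathbb C$ with curvature one and finite area. By the theorem of Chen and Li~\cite{CL}, this metric is round and has area $4\pi$. So $\omega$ has no atom at $\infty$, and it is a M\"obius image of $\sigma_0$.

The M\"obius maps that balance these parametrisations stay in a compact set. Otherwise, as $\omega$ has no atoms, the balanced measures would subconverge to a Dirac mass. In the balanced parametrisations, $\omega$ is therefore a balanced M\"obius image of $\sigma_0$, that is, $\omega=\sigma_0$. Then $y_\infty=0$, $e^{|y|}$ is bounded in every $L^s$, and $\bar w\to0$. The claim follows.

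\emph{Step 2.} Take a balanced parametrisation. By Step 1, if $\eps_0$ is small, then $\|w\|_{L^4}$ is small and $\|e^{|w|}\|_{L^4}\leq C$. The function $J=e^{2w}-1-2w$ satisfies $|J|\leq2w^2e^{2|w|}$, so $\|J\|_{L^1}\leq C\|w\|_{L^4}^2$. We have
\[
 -(\Delta_0+2)(w+f)=J-2f+E,\qquad2\int xw\,d\sigma_0=-\int xJ\,d\sigma_0 .
\]
The kernel of $\Delta_0+2$ is spanned by the components of $x$. The elliptic estimate for $L^1$ data thus gives $\|w\|_{W^{1,7/4}}\leq C\sqrt\eps+C\|w\|^2_{L^4}$, and the last term can be absorbed. Finally, the $g_0$-gradient of a $\gamma$-distance function is bounded by $e^w\in L^4$. Morrey's inequality then bounds the diameter.
\end{proof}

\subsection{Minimal spheres in an almost cylindrical metric}

\begin{proof}[Proof of Proposition~\ref{prop:spheres}]
Constants denoted by $C$ depend only on $(M,g)$, $G$, $K$ and $\mu$.

\emph{Step 1: the conformal factor.} Let $K'$ be a compact neighbourhood of $K$. There is $a_K>0$ with the following property. Let $P$ be a positive weight with $|\nabla\log P|\leq16|\nabla\log G|$ on $K'$, and let $E$ minimise $\int_{\partial E}P^2d\sigma$ in $K'$ among the sets containing $K$. If $\partial E$ meets $\partial K$, then $|\partial E\cap K'|\geq a_K$. This is the density estimate for almost minimisers of the perimeter \cite[Chapter~21]{Mag}. Fix $L\geq\max\{1,|\mu|,2\sup G\}$ such that
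\begin{equation}\label{eq:L}
 a_K\Big(\frac L{16}\min_{K'}G^2\Big)^2>4\pi .
\end{equation}
Since $1/t$ is not integrable at $0$, there is a smooth function $\beta\colon[0,+\infty)\to[-L,\mu]$ with
\[
 \beta=\mu\ \text{ near }0,\qquad\beta=-L\ \text{ on }[\delta,+\infty),\qquad|t\beta'(t)|\leq\delta .
\]
Define $P_0$ on $[0,\sup G]$ by $P_0(0)=0$, $P_0'(0)=1$ and $P_0''(t)=-\beta(t)-t$. For small $\delta$ we have $1/2\leq P_0'\leq2$ on $[0,\delta]$, and $L/2\leq P_0''\leq L$ for $t\geq\delta$. In particular, $P_0\geq t/2$ everywhere, and
\begin{equation}\label{eq:Pbig}
 P_0\geq Lt^2/16,\qquad0<P_0'/P_0\leq16/t\qquad\text{for }t\geq2\delta .
\end{equation}
We take $2\delta\leq\min_{K'}G$.

Choose $\mu'\in(\ma,\mu)$ in Lemma~\ref{lem:competitor}. For suitable large $s$, we have $E_s\supseteq K'$ and
\[
 \int_{\partial E_s}P_0(G)^2d\sigma\leq4\pi\Big(1+\frac{\mu'-\mu}s+O(s^{-2})\Big)<4\pi .
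\]
As $E_s$ has finite volume, it meets suitable large distance spheres in sets of arbitrarily small area. Cutting it off along one of them, we find a bounded set $E^0\supseteq K$ of finite perimeter and $a>0$ with $\int_{\partial E^0}P_0(G)^2d\sigma\leq4\pi-2a$. Fix $\eta,\theta\in(0,\delta)$ so small that $P=P_0+\eta$ satisfies
\begin{equation}\label{eq:eta}
 \int_{\partial E^0}P(G)^2d\sigma\leq4\pi-a,\qquad18\pi\eta L+4\pi\theta\leq a/2 .
\end{equation}
We also write $P$ and $P'$ for $P(G)$ and $P'(G)$. The metric $\tilde g=P^2g\geq\eta^2g$ is complete. Outside $K_0$, where $G$ is harmonic, its scalar curvature is
\[
 \tilde\Sc=P^{-2}\Sc+2\big(P'^2-2PP''\big)q^2,\qquad q:=P^{-2}|\nabla G| .
\]
We have $(P_0'^2-2P_0P_0'')'=2P_0(\beta'+1)$ and $P_0''\leq L$. It follows that
\begin{equation}\label{eq:scal}
 \tfrac12\tilde\Sc\geq\big(1-4\delta\min\{G,\delta\}-2\eta L+\tfrac12G^2\big)q^2 .
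\end{equation}

\emph{Step 2: the minimiser.} Let $D\supseteq K'\cup E^0$ be a compact set, to be chosen in Step 5. Take a smooth proper function $d$, bounded below, with $d\leq0$ on $D$ and $|\nabla d|_{\tilde g}\leq1$. Take a smooth function $\xi$ that vanishes on $(-\infty,0]$, satisfies $0\leq\xi'\leq\theta+\xi^2/2$, and blows up at a regular value $d_*$ of $d$. Let $h=-\xi(d)$, and minimise
\[
 |\partial E|_{\tilde g}-\int_Eh\,d\mathrm{vol}_{\tilde g}\qquad\text{among the sets }K\subseteq E\Subset\{d<d_*\}.
\]
The level sets of $d$ close to $d_*$ are barriers, so a minimiser $E$ exists, as usual for $\mu$-bubbles \cite{Gro,Zhu}. Comparison with $E^0$ gives $|\partial E|_{\tilde g}\leq4\pi-a$. By~\eqref{eq:L} and~\eqref{eq:Pbig}, $\partial E$ does not meet $K$. Hence it is smooth, with $\tilde g$-mean curvature $h$. By Lemma~\ref{lem:top}, it has a component $\Sigma$ with $W_\Sigma\supseteq K$.

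Let $\gamma=\tilde g|_\Sigma$, with Gauss curvature $\kappa$, measure $\tilde\sigma$ and area $A\leq4\pi-a$. The second variation formula and the Gauss equation give
\[
 -\Delta_\gamma+\kappa\geq\tfrac12\tilde\Sc+\tfrac34h^2-|\nabla h|_{\tilde g}\geq\tfrac12\tilde\Sc-\theta .
\]
By~\eqref{eq:scal}, we obtain
\begin{equation}\label{eq:stab}
 -\Delta_\gamma+\kappa\geq Q+\tfrac12G^2q^2,\qquad Q:=\big(1-4\delta\min\{G,\delta\}-2\eta L\big)q^2-\theta .
\end{equation}

\emph{Step 3: almost equality in~\eqref{eq:stab}.} In this step, all integrals are taken with respect to $\tilde\sigma$. Let $\nu$ be the outer $g$-unit normal of $W_\Sigma$, let $q_\nu=-P^{-2}\partial_\nu G$, and write $q^2=q_\nu^2+q_\top^2$. By~\eqref{eq:flux}, $\int q_\nu=4\pi$. Therefore
\begin{equation}\label{eq:E}
 \mathcal E:=\int\big((q_\nu-1)^2+q_\top^2\big)=\int q^2-8\pi+A,\qquad\int q^2\geq\int q_\nu^2\geq\frac{16\pi^2}A\geq4\pi .
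\end{equation}
Test~\eqref{eq:stab} with a constant, and use $\int\kappa\leq4\pi$. Since $Q\geq q^2/2-\theta$, we first get $\int q^2\leq9\pi$. Set
\[
 \eps:=\delta\int\min\{G,\delta\}q^2\leq9\pi\delta^2 .
\]
By~\eqref{eq:eta}, $\int|Q-q^2|\leq4\eps+a/2$. The same test then gives
\[
 \mathcal E+(4\pi-A)+\frac12\int G^2q^2\leq4\eps+\frac a2 .
\]
Since $4\pi-A\geq a$, we deduce
\begin{equation}\label{eq:small}
 a\leq8\eps,\qquad\eta\leq\eps,\qquad\mathcal E\leq8\eps,\qquad\int G^2q^2\leq16\eps,\qquad\int|Q-q^2|\leq8\eps .
\end{equation}
Moreover, $\int|q^2-1|\leq\mathcal E+2\int|q_\nu-1|\leq C\sqrt\eps$. Thus Lemma~\ref{lem:unif} applies, with $C\eps$ in place of $\eps$. We write $\gamma=e^{2w}g_0$ as in that lemma.

\emph{Step 4: the radius.} Define $r$ by requiring $\ell=\log(rP)$ to have zero $\sigma_0$-mean. Then $g|_\Sigma=r^2e^{2u}g_0$ with $u=w-\ell$. By conformal invariance of the Dirichlet integral,
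\[
 \|\nabla\ell\|_{L^2}^2=\int P'^2q_\top^2\,d\tilde\sigma\leq C\eps .
\]
By the Moser--Trudinger inequality, $\|e^{|\ell|}-1\|_{L^{12}}\leq C\sqrt\eps$. Now use $q^2\leq2+2(q_\nu-1)^2+q_\top^2$ and $G\leq2P=2e^\ell/r$ in the definition of $\eps$. This gives
\[
 \eps\leq2\delta\int G\,d\tilde\sigma+2\delta^2\mathcal E\leq C\delta/r+16\delta^2\eps .
\]
On the other hand, $P\leq\eta+CG$ and $1\leq2q^2+2(q_\nu-1)^2$. So Jensen's inequality and~\eqref{eq:small} give $r^{-2}\leq C\int P^2d\tilde\sigma\leq C\eps$. Altogether,
\begin{equation}\label{eq:scale}
 \eps\leq C\delta/r,\qquad1/r\leq C\sqrt\eps\leq C\delta .
\end{equation}
Since $|P-G|\leq\eta+CG^2$, we have $|rG-e^\ell|\leq C\delta(1+e^{2\ell})$. Let $z=e^wq_\nu$, so that $z-1=e^w(q_\nu-1)+(e^w-1)$. We obtain
\begin{equation}\label{eq:Gz}
 \|rG-1\|_{L^4}\leq C\delta,\qquad\|e^w-1\|_{L^2}+\|z-1\|_{L^2}\leq C\sqrt\eps .
\end{equation}
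As $-\partial_\nu G\,d\sigma=ze^wd\sigma_0$, this proves (3).

\emph{Step 5: $\Sigma$ is $\tilde g$-minimal.} By~\eqref{eq:flux} and \eqref{eq:small}--\eqref{eq:Gz},
\[
 \int_{M\sm W_\Sigma}|\nabla G|^2=\int Gze^wd\sigma_0\geq\frac1r\geq\frac aC .
\]
Here $a$ does not depend on $D$, and $\nabla G\in L^2(M)$. So there is a connected region $D_1\supseteq K$, independent of $D$, that is not contained in $W_\Sigma$. Then $\Sigma$ meets $D_1$. By Lemma~\ref{lem:unif}, $\Sigma$ lies within $\tilde g$-distance $C$ of $D_1$. We choose $D$ to contain this compact neighbourhood. Then $h=0$ on $\Sigma$.

\emph{Step 6: conclusion.} Minimality for $\tilde g$ means that $H=-2\partial_\nu\log P=2PP'q_\nu$. Hence
\[
 b=zP'-1=(z-1)+(P'-1)+(z-1)(P'-1).
\]
We have $|P'-1|\leq CG\leq C$, so $\|b\|_{L^2}\leq C\sqrt\eps+C/r\leq C\sqrt\eps$. The embedding $W^{1,4/3}\subset H^{1/2}$ and H\"older's inequality give
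\[
 \|e^{u/2}-1\|_{H^{1/2}}\leq C\|e^{|u|/2}\|_{L^6}\|u\|_{W^{1,7/4}}\leq C\sqrt\eps .
\]
In view of~\eqref{eq:scale}, this proves (1). By~\eqref{eq:E}, $\int z^2d\sigma_0\geq4\pi$, and so
\[
 2\int(z-1)\,d\sigma_0=\int(z^2-1)\,d\sigma_0-\|z-1\|_{L^2}^2\geq-C\eps .
\]
Finally, $P'-1\geq-\mu G-G^2/2$ because $\beta\leq\mu$. Together with~\eqref{eq:scale} and~\eqref{eq:Gz}, these two bounds give~(2).
\end{proof}

\section{Asymptotically flat approximations}\label{sec:glue}

\begin{Proposition}\label{prop:glue}
Let $\mu\geq\ma$ be real. There are open sets $M_j\subseteq M$ with connected unbounded complement, eventually containing any compact set, and complete harmonically flat metrics $g_j$ on $M_j$, with $\Sc\geq0$, minimal boundary and ADM mass $m_j$, such that the following hold.
\begin{enumerate}
\item $g_j\to g$ smoothly on compact sets, and $\limsup m_j\leq\mu$.
\item If $f_j\in\Di(M_j,g_j)$ have bounded $g_j$-energy and $0\leq f_j\leq1$, then a subsequence converges weakly in $W^{1,2}_{\rm loc}(M)$ to an element of $\Di(M)$.
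\end{enumerate}
\end{Proposition}

\begin{proof}
Apply Proposition~\ref{prop:spheres} along an exhaustion, with $\mu+1/j$ in place of $\mu$ and with $C\delta\leq1/j$. We get spheres $\Sigma_j=\partial\Omega_j$ and radii $r_j\to+\infty$. We often omit the index $j$.

\emph{Step 1: a trace property.} Let $f_j\in W^{1,2}(\Omega_j)$ have bounded $g$-energy, with $0\leq f_j\leq1$. Suppose that $f_j\to f$ in $L^2_{\rm loc}(M)$, and that the traces on $\Sigma_j$ tend to zero in $\sigma_0$-measure. We claim that $f\in\Di$. Indeed,
\[
 \int_{\Omega_j}\langle\nabla G,\nabla f_j\rangle=\int\Theta f_j+\int_{\Sigma_j}f_j\,\partial_\nu G\,d\sigma,
\]
and the last term tends to zero by Proposition~\ref{prop:spheres}\,(3). Hence $\int_M\langle\nabla G,\nabla f\rangle=\int\Theta f$. Decompose $f=f^0+f^1$, with $f^0\in\Di$ and $f^1$ orthogonal to $\Di$ for the energy. The function $f^1$ is harmonic with Neumann condition. Its negative part $(f^0-f)_+$ belongs to $\Di$ because $f\geq0$, so orthogonality gives $f^1\geq0$. By~\eqref{eq:green}, $\int\Theta f^1=\int\langle\nabla G,\nabla f^1\rangle=0$. The strong maximum principle gives $f^1=0$.

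\emph{Step 2: the gluing.} Let $X=\{|x|\geq r\}\subset\R^3$, and identify $\partial X$ with $\Sigma$ through $\Sp^2$. Consider the pairs $\phi\in W^{1,2}(\Omega)$, $\psi\in1+\Di(X)$ with $\psi=e^{u/2}\phi$ on $\Sigma$, and set
\[
 \mathcal I=\int_\Omega|\nabla\phi|^2+\int_X|\nabla\psi|^2,\qquad\mathcal F=\mathcal I+\frac r2\int_{\Sp^2}b\psi^2d\sigma_0 .
\]
The Euclidean trace inequality reads
\begin{equation}\label{eq:trace}
 r\|v\|_{L^4(\Sp^2)}^2\leq C\int_X|\nabla v|^2\qquad\text{for }v\in\Di(X),
\end{equation}
with $C$ universal. Since $r\|b\|_{L^2}^2\to0$, it implies
\begin{equation}\label{eq:FI}
 \Big|\mathcal F-\mathcal I-\frac r2\int b\,d\sigma_0\Big|\leq C\|b\|_{L^2}\big(\sqrt{r\mathcal I}+\mathcal I\big)\leq\frac12\mathcal I+o(1).
\end{equation}
For large $j$, the quadratic part of $\mathcal F$ is thus coercive, and $\mathcal F$ has a minimiser $(\phi,\psi)$. Taking absolute values, we may assume that it is nonnegative. The competitor given by the constant $1$ and the harmonic extension of $e^{u/2}$ has $\mathcal I\leq Cr\|e^{u/2}-1\|^2_{H^{1/2}}=o(1)$. By~\eqref{eq:FI}, the minimiser therefore satisfies
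\begin{equation}\label{eq:min}
 \mathcal I=o(1),\qquad\mathcal F=\frac r2\int b\,d\sigma_0+o(1)\geq-2\pi\mu-o(1).
\end{equation}

The functions $\phi$ and $\psi$ are harmonic, $\phi$ satisfies the Neumann condition on $\partial M$, and
\begin{equation}\label{eq:transm}
 e^{3u/2}\partial_\nu\phi-\partial_{|x|}\psi+\frac b{2r}\psi=0\qquad\text{on }\Sigma .
\end{equation}
This is an elliptic transmission problem with smooth data, so both functions are smooth up to $\Sigma$. They are positive by the maximum principle and Hopf's lemma. The metrics $\phi^4g$ and $\psi^4g_{\R^3}$ have nonnegative scalar curvature and induce the same metric on $\Sigma$. Equation~\eqref{eq:transm} is equivalent to
\[
 \phi^{-2}\Big(H+\frac{4\partial_\nu\phi}\phi\Big)=\psi^{-2}\Big(\frac2r+\frac{4\partial_{|x|}\psi}\psi\Big),
\]
so they also induce the same mean curvature. The boundary $\partial M$ stays minimal. The mass $m$ of the glued metric is given by $\psi=1+m/(2|x|)+O(|x|^{-2})$. Integrating by parts and using~\eqref{eq:transm}, we find $\mathcal F=-2\pi m$. By~\eqref{eq:min}, $m\leq\mu+o(1)$.

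By~\eqref{eq:trace} and~\eqref{eq:min}, the traces of $\psi_j$, and hence those of $\phi_j$, tend to $1$ in measure. Apply Step 1 to $\min\{1,|\phi_j-1|\}$. Every limit of these functions is a constant that belongs to $\Di$, hence zero. By Harnack's inequality and elliptic estimates, $\phi_j\to1$ smoothly on compact sets.

We identify $M_j=\Omega_j\cup X_j$ with the union of $\Omega_j$ and an open collar of $\Sigma_j$ in $M$. By (E), we can smooth the glued metric to a metric $g_j$ that is within a factor $2$ of it and satisfies (1).

\emph{Step 3: proof of (2).} We have $|\nabla(f_j\min\{\phi_j,1\})|\leq\phi_j|\nabla f_j|+|\nabla\phi_j|$. So $f_j\min\{\phi_j,1\}$ has bounded $g$-energy on $\Omega_j$. In the same way, $f_j\min\{\psi_j,1\}\in\Di(X_j)$ has bounded Euclidean energy. Since $r_j\to+\infty$, \eqref{eq:trace} shows that the traces of $f_j$ tend to zero in measure. It remains to apply Step 1 to $f_j\min\{\phi_j,1\}$.
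\end{proof}

By (A), $m_j\geq0$ for every choice of $\mu\geq\ma$. Therefore $\ma\geq0$. \emph{From now on, $(M_j,g_j)$ is the sequence obtained for $\mu=\ma$.} Property (2) holds along every subsequence. Applied to capacitary potentials, it gives
\begin{equation}\label{eq:lsc}
 \cp_2(K)\leq\liminf_{j\to+\infty}\cp_2(K;g_j)\qquad\text{if $K$ is a region or $K=\partial M$.}
\end{equation}

\section{Relation between the isoperimetric and the isocapacitary masses}\label{sec:equiv}

Let $T_j$ be the trapped region of $M_j$, let $\tau_j$ be its capacitary potential, and let $x_j\colon M_j^{\rm ext}\to\R^3$ be the map given by (C). Set $\Gamma_j^{ab}=\langle\nabla x_j^a,\nabla x_j^b\rangle$ and
\[
 f_j=\max\big\{\tau_j,\min\{1,2|\Gamma_j-\mathrm{Id}|\}\big\}\ \text{ on }M_j\sm T_j,\qquad f_j=1\ \text{ on }T_j .
\]
On $\{f_j<1\}$, the map $x_j$ is a local diffeomorphism with $\frac12\mathrm{Id}\leq\Gamma_j\leq\frac32\mathrm{Id}$. The function $f_j$ is Lipschitz and vanishes at infinity. By (A) and (C), its energy is at most $Cm_j$. By Proposition~\ref{prop:glue}\,(2), every subsequence has a further subsequence along which $f_j\to f\in\Di$ in $L^2_{\rm loc}$.

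Fix a smooth cutoff $\zeta\colon[0,+\infty)\to[0,1]$ that equals $1$ on $[0,1/2]$ and $0$ on $[3/4,+\infty)$. The next lemma takes the place of an isoperimetric inequality, which may fail on $M$.

\begin{Lemma}\label{lem:smallcomp}
Suppose that $f_j\to f$. For each $A_0>0$ there is $C>0$ with the following property. Let $E\subset M$ be a region, and let $j$ be large depending on $E$. If $F\subset M_j^{\rm ext}$ is bounded and has $C^1$ boundary, and each component $F_i$ of $F$ has perimeter at most $A_0$, then, with respect to $g_j$,
\[
 |E\cap(F\cup T_j)|\leq C(1+|\partial F|).
\]
\end{Lemma}

\begin{proof}
If $v\geq0$ has compact support in $\{f_j<1\}$, consider the function $y\mapsto\sum_{x_j(z)=y}v(z)$ on $\R^3$. The Euclidean Sobolev inequality for it gives $\|v\|_{L^{3/2}}\leq C\|\nabla v\|_{L^1}$, with $C$ universal. This extends to $BV$ functions, and it implies $\|v\|_{L^6}\leq C\|\nabla v\|_{L^2}$. Applying the latter to a bump function of $f_j$, we see that $\{1/2\leq f_j\leq3/4\}$ has uniformly bounded volume. Hence $\int|\nabla\zeta(f_j)|\leq C$. Now take $v=\zeta(f_j)\mathbf 1_{F_i}$. We get
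\[
 |F_i\cap\{f_j\leq1/2\}|\leq C\Big(|\partial F_i|+\int_{F_i}|\nabla\zeta(f_j)|\Big)^{3/2}\leq C\Big(|\partial F_i|+\int_{F_i}|\nabla\zeta(f_j)|\Big),
\]
and we sum over $i$. Finally, $|E\cap\{f_j>1/2\}|\leq|\{f>1/4\}|+1$ for large $j$, and this is finite by~\eqref{eq:finvol}.
\end{proof}

The passage from Hawking mass bounds to the isoperimetric mass goes back to Huisken, see~\cite{JL}. The variational argument below is close to the one in \cite[Appendix~C]{CESY}.

\begin{Proposition}\label{prop:upper}
We have $\ma_\iso\leq\liminf m_j$.
\end{Proposition}

\begin{proof}
Let $m'>\liminf m_j$. Pass to a subsequence with $m_j\leq m''<m'$ and $f_j\to f$. Set
\[
 \Phi(A)=\frac{A^{3/2}}{6\sqrt\pi}+\frac{m'}2A,\qquad\text{so that}\qquad\Phi'(4\pi r^2)=\frac{r+m'}2 .
\]
Fix a region $E\subset M$, and work with $g_j$ for large $j$. Fill in the boundary spheres of $M_j^{\rm ext}$ with balls, and maximise
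\[
 \mathcal J(F)=|F\cap(E\sm T_j)|-\Phi(|\partial F|)
\]
among the bounded sets of finite perimeter that contain these balls. A maximiser $F$ exists, because the end is foliated by mean convex spheres. It is outward minimising, and it is an almost minimiser of the perimeter with a smooth obstacle. So $\partial F$ is of class $C^{1,\alpha}\cap W^{2,2}$. If $|\partial F|=4\pi r^2$, the first variation gives $0\leq H\leq2/(r+m')$ off the obstacle, while $H=0$ almost everywhere on it. By (B), a component of $\partial F$ of area $4\pi s^2$ satisfies
\[
 \frac s2\Big(1-\frac{s^2}{(r+m')^2}\Big)\leq m'' .
\]
The left-hand side is concave in $s$. Its values at $s=4m'$ and $s=r$ tend to $2m'$ and $m'$ as $r\to+\infty$. Hence there is $r_0\geq4m'$, depending only on $m'$ and $m''$, such that $r\geq r_0$ forces $s\leq4m'$. In every case, then, $s\leq r_0$.

The filled manifold is diffeomorphic to $\R^3$ and $F$ is outward minimising, so each component of $F$ has connected boundary. Lemma~\ref{lem:smallcomp} with $A_0=4\pi r_0^2$ gives
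\[
 \mathcal J(F)+|E\cap T_j|\leq C(1+|\partial F|)-\Phi(|\partial F|)\leq C,
\]
with $C$ independent of $E$ and $j$. We compare $F$ with the union of $E\sm T_j$ and the balls. By (A), this union has perimeter at most $|\partial E|+16\pi m'^2$. Letting $j\to+\infty$, we obtain, for the metric $g$,
\[
 |E|\leq\Phi\big(|\partial E|+16\pi m'^2\big)+C\qquad\text{for every region }E .
\]
As $M$ has infinite volume, the perimeters diverge along every exhaustion, and $\ma_\iso\leq m'$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv} and of Theorem~\ref{thm:structure}\,(1)]
For $1\leq p\leq2$, Propositions~\ref{prop:upper} and~\ref{prop:glue} and Lemma~\ref{lem:mono} give
\[
 \ma_\iso\leq\liminf m_j\leq\limsup m_j\leq\ma^{(2)}_\iso\leq\ma^{(p)}_\iso\leq\ma_\iso .
\]
The example for $p>2$ is constructed in Appendix~\ref{app:examples}.
\end{proof}

\section{Proof of Theorem~\ref{thm:penrose}}\label{sec:penrose}

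We now know that all the masses in the statement equal $\ma\geq0$, and that $m_j\to\ma$. Suppose that $\partial M\neq\varnothing$. Let $\chi_j$ be the capacitary potential of $\partial M$ in $M_j$, and let $c_j=\cp_2(\partial M;g_j)$. By (A), $c_j\leq m_j$. So~\eqref{eq:lsc} proves~\eqref{eq:masscap}. In particular $\ma>0$, since $M$ is nonparabolic.

For the area inequality, we must show that the horizons of the $M_j$ do not drift to infinity. To prepare for the equality case, we allow a small conformal change, which is the first step of Bray's flow. Given $t_j\geq0$ with $t_j\to0$, let $g_j'=(1-t_j+t_j\chi_j)^4g_j$. This metric has $\Sc\geq0$ and mass
\begin{equation}\label{eq:newmass}
 m_j'=(1-t_j)^2m_j+2t_j(1-t_j)c_j .
\end{equation}
The mean curvature of $\partial M$ is nonpositive with respect to the normal pointing into $M$. Hence there is a smooth stable minimal surface $S_j\subset M_j$ of least $g_j'$-area among those enclosing $\partial M$.

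\begin{Lemma}\label{lem:horizon}
If $\partial M$ is outermost, then $|S_j|_{g_j'}\to|\partial M|$, and $S_j\to\partial M$ in the Hausdorff distance.
\end{Lemma}

\begin{proof}
Clearly $\limsup|S_j|\leq|\partial M|$. Fix a connected region $K\supseteq K_0$ with $\cp_2(K)>\ma$. Suppose that a component $S$ of $S_j$ misses $K$. Since $M\sm M_j$ is connected and unbounded, $W_S\subset M_j$. If $W_S$ is disjoint from $K$, then $S_j\sm S$ still encloses $\partial M$, against the minimality of $S_j$. If $W_S\supseteq K$, then (A) gives $m_j'\geq\cp_2(K;g_j')$, which contradicts~\eqref{eq:lsc} for large $j$. So every component of $S_j$ meets $K$.

By Corollary~\ref{cor:compact}, the $S_j$ stay in a compact set, and they subconverge smoothly, possibly with multiplicity, to a closed minimal surface. The components of odd multiplicity enclose $\partial M$. Since $\partial M$ is outermost, they form $\partial M$ itself. The area bound then excludes other components and higher multiplicities.
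\end{proof}

Let $A_j$ be the least $g_j$-area of a surface enclosing $\partial M$. Lemma~\ref{lem:horizon} with $t_j=0$ gives $A_j\to|\partial M|$. By (A), $m_j\geq\sqrt{A_j/16\pi}$, and~\eqref{eq:penrose} follows.

\subsection*{The equality cases}
Equality holds in $\R^3$ and in the Schwarzschild exteriors, since there $\ma_\iso=\ma_\ADM$ \cite{JL}. We prove the converse statements.

If $\ma=0$, then $\partial M=\varnothing$. The spinors $\Psi_j$ given by (D) satisfy $\int|\nabla\Psi_j|^2\to0$. Apply Proposition~\ref{prop:glue}\,(2) to $\min\{1,||\Psi_j|-1|\}$. The limit is a constant in $\Di$, so $|\Psi_j|\to1$ locally in measure, and in $L^2_{\rm loc}$ by the Poincar\'e inequality. On each small ball, $\Psi_j$ thus subconverges to a parallel spinor of unit length. Hence $g$ is Ricci flat, and so flat. The only complete flat nonparabolic $3$-manifold is $\R^3$.

Now let $\partial M\neq\varnothing$. We claim that equality in~\eqref{eq:masscap} or in~\eqref{eq:penrose} implies
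\begin{equation}\label{eq:mc}
 m_j-c_j\to0 .
\end{equation}
For~\eqref{eq:masscap}, this follows from~\eqref{eq:lsc}. For~\eqref{eq:penrose}, choose $t_j\to0^+$ so slowly that $m_j-\ma$ and $A_j-16\pi\ma^2$ are both $o(t_j)$. By Lemma~\ref{lem:horizon} and boundary gradient estimates, $\chi_j\to1$ uniformly on $S_j$. Thus $|S_j|_{g_j'}\geq(1-o(t_j))A_j$. By (A) and~\eqref{eq:newmass},
\[
 \ma-2t_j(m_j-c_j)+o(t_j)=m_j'\geq\ma-o(t_j),
\]
which proves~\eqref{eq:mc}.

We now use the doubling of Bunting and Masood-ul-Alam~\cite{BMuA}, as in~\cite{Bray}. Glue two copies of $M_j$ along $\partial M$, with the metrics $(1-\chi_j/2)^4g_j$ and $(\chi_j/2)^4g_j$. The mean curvatures match. The second end closes up smoothly by adding a point, because $g_j$ is harmonically flat. The resulting manifold has $\Sc\geq0$ and mass $m_j-c_j\to0$. Smooth it by (E), and take the spinor $\Psi_j$ given by (D).

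By Proposition~\ref{prop:glue}\,(2), $\chi_j$ subconverges smoothly on compact sets to a harmonic function $\chi\in\Di$, with $\chi=1$ on $\partial M$ and $0<\chi<1$ elsewhere. On the first copy, the metric is uniformly equivalent to $g_j$, so $|\Psi_j|\to1$ in $L^2_{\rm loc}$ there, as above. By the Poincar\'e inequality, the same holds on the whole double of $M$. Consequently, both $g_+=(1-\chi/2)^4g$ and $g_-=(\chi/2)^4g$ are flat.

Write $g_-=y^{-2}g_+$, where $y=(2/\chi-1)^2$ is nonconstant. Comparing the Ricci tensors gives $\nabla^2y=\lambda g_+$ and $|\nabla y|^2=2\lambda y$ with respect to $g_+$. As $g_+$ is flat, $\lambda$ is a constant, necessarily positive. Thus $\varrho=\sqrt{2y/\lambda}$ satisfies $|\nabla\varrho|=1$ and $\nabla^2\varrho^2=2g_+$, and it attains its minimum $\varrho_0$ exactly on $\partial M$. Since $g_+$ is complete, the gradient flow of $\varrho$ shows that $g_+=d\varrho^2+\varrho^2\gamma$ on $[\varrho_0,+\infty)\times\partial M$. By flatness, $\gamma$ has curvature one. So $\partial M$, being connected and orientable, is the unit sphere. Finally, $g=(1+\varrho_0/\varrho)^4g_+$ is a Schwarzschild metric. \qed

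\section{Proof of Theorem~\ref{thm:structure}}\label{sec:chart}

Only part (2) remains. We use the notation of Section~\ref{sec:equiv}, and pass to subsequences freely.

\emph{Step 1: the limit map.} The surfaces $\partial M_j^{\rm ext}$ are stable and have bounded area by (A). By Corollary~\ref{cor:compact}, they converge on compact sets to a locally finite union $S_\infty$ of disjoint closed minimal surfaces. A compact subset of a bounded component of $M\sm S_\infty$ is separated from infinity by $\partial M_j^{\rm ext}$ for large $j$. So it lies in $T_j$, and $f=1$ on these components.

There is at most one unbounded component. Indeed, far away points of two such components can be joined by a path that misses every component of $S_\infty$ meeting $K_0$. Any other component $S$ (or the boundary of its tubular neighbourhood, if $S$ is one-sided) bounds a compact set by Lemma~\ref{lem:top}. This set does not contain the endpoints, so the path can be rerouted along its outer side. By~\eqref{eq:finvol}, $f<1/2$ on a set of infinite volume. Hence there is exactly one unbounded component $U$, and its compact subsets eventually miss $T_j$.

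By (C), the functions $|\nabla x_j^a|^{1/2}$ have bounded energy, and they are bounded on $\{f_j<1\}$. By the Poincar\'e inequality, $\nabla x_j$ is bounded in $L^1_{\rm loc}(U)$. After translations, the $x_j$ thus converge smoothly on compact subsets of $U$ to a harmonic map $x$. The $\tau_j$ converge as well, and their limit tends to $1$ at $\partial U$ by boundary gradient estimates. So $f$ is continuous, equals $1$ outside $U$, and is locally Lipschitz on $U$. On $\{f<1\}$, the map $x$ is a local chart with $|g^{ab}-\delta^{ab}|\leq f/2$. By (C) and Fatou's lemma,
\begin{equation}\label{eq:L2}
 \int_{\{f<1\}}\big(|\partial g|^2+\Sc\big)\leq C\ma,
\end{equation}
with $C$ universal.

\emph{Step 2: counting preimages.} On $\R^3$, define
\begin{equation}\label{eq:w}
 w_j(y)=\Big(\sum_{x_j(z)=y}\zeta(f_j(z))^2\Big)^{1/2}.
\end{equation}
The map $x_j$ is proper and is a chart near infinity. So $w_j$ is Lipschitz and equals $1$ outside a compact set. By the Cauchy--Schwarz inequality, $\int|\nabla w_j|^2\leq C\int|\nabla f_j|^2\leq C$, whence $\|w_j-1\|_{L^6}\leq C$. Let $n(y)$ be the number of points of $x^{-1}(y)\cap\{f<1/2\}$. These points are nondegenerate, so $n\leq\liminf w_j^2$. Therefore
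\begin{equation}\label{eq:n}
 (\sqrt n-1)_+\in L^6(\R^3).
\end{equation}
In particular, $\{f<1/2\}\cap x^{-1}(B)$ has finite volume for every ball $B$.

\emph{Step 3: properness and decay.} Let $\varphi_k\in C_c^\infty(\R^3)$ be nonnegative and equal to $1$ on $\{|y|\leq k\}$. The functions $e_k=\zeta(2f)\varphi_k(x)+(kf-1)_+$ are bounded, have finite energy and vanish outside a set of finite volume. So they belong to $W^{1,2}(M)$. By completeness, there are compactly supported cutoffs $\theta_k$, equal to $1$ on an exhaustion, with $\|(1-\theta_k)e_k\|_{W^{1,2}}\leq2^{-k}$. Set
\[
 \hat f=\max\Big\{4f,\ 2\sum_k(1-\theta_k)e_k\Big\}\in\Di .
\]
The sum is locally finite. At a point of $\{\hat f\leq1\}$ outside the support of $\theta_k$, we have $e_k\leq1/2$, so $|x|>k$ and $f\leq2/k$. Thus, on the closed set $\{\hat f\leq1\}$, the map $x$ is proper and $g_{ab}\to\delta_{ab}$ at infinity.

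\emph{Step 4: injectivity.} Define $w$ as in~\eqref{eq:w}, with $x$ and $\hat f$ in place of $x_j$ and $f_j$. By properness, $w$ is locally Lipschitz. It has finite energy, so $w-c\in L^6$ for some constant $c$. Since $w^2\leq n$, \eqref{eq:n} gives $c\leq1$. The set $\{\hat f\leq1/2\}$ has infinite volume, so $\int_{\{w\geq1\}}w^2=+\infty$. Hence $c=1$. Put
\[
 \bar f=\min\big\{1,\max\{2\hat f,\,5(w\circ x-1)\}\big\}\ \text{ on }\{\hat f<1/2\},\qquad\bar f=1\ \text{ elsewhere}.
\]
On $\{\bar f<1\}$ we have $\zeta(\hat f)=1$ and $w\circ x<\sqrt2$, so $x$ is injective there. It follows that $\bar f$ has finite energy. Moreover,
\[
 |\{\bar f\geq1/2\}|\leq|\{\hat f\geq1/4\}|+C\int_{\{w\geq11/10\}}w^2<+\infty .
\]
So $(2\bar f-1)_+\in W^{1,2}(M)\cap W^{1,1}(M)$. By the coarea formula, for a suitable $t\in(1/2,1)$ the closed set $Z=\{\bar f\geq t\}$ has finite volume, perimeter and capacity. The map $x$ is a chart on $M\sm Z$. The complement of its image lies in $\{w=0\}\cup x(Z\cap\{\hat f\leq1\})$, which has finite volume. Together with Step 3 and~\eqref{eq:L2}, this completes the proof. \qed

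\appendix

\section{Stable minimal surfaces of finite area}\label{app:stable}

For positive scalar curvature, the following lemma is due to Gromov and Lawson \cite[Theorem~8.8]{GL}. We give a proof that covers $\Sc\geq0$, without any claim of novelty.

\begin{Lemma}\label{lem:GL}
A complete, connected, two-sided stable minimal surface $(S,\gamma)$ of finite area, immersed in an orientable $3$-manifold with $\Sc\geq0$, is compact.
\end{Lemma}

\begin{proof}
Suppose not. By \cite[Theorem~1]{FC} and its proof, there is a positive Jacobi field $e^v$ such that $e^{2v}\gamma$ is complete. The Gauss equation gives $\kappa-\Delta v\geq|\nabla v|^2$, so this metric has nonnegative curvature. If it is flat, then $v$ is constant and the area of $S$ is infinite. Otherwise, by the theorems of Cohn-Vossen and Huber, $S$ is conformal to $\mathbb C$ and $e^{2v}\gamma$ has total curvature at most $2\pi$.

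In the coordinates $z=e^{t+i\vartheta}$, write $\gamma=e^{2w}(dt^2+d\vartheta^2)$. Let $\bar w(t)$ and $\bar v(t)$ be the means over circles, and $Y=\bar w+\bar v$. The total curvature of $\{|z|<e^t\}$ is $2\pi(1-Y'(t))$, so $Y'\geq0$. Moreover, $-Y''\geq\bar v'^2$. Integrating twice, we get $\int_0^Tt\bar v'^2\,dt\leq Y(T)-Y(0)$. Therefore
\[
 \bar v(T)-\bar v(1)\leq\int_1^T\Big(t\bar v'^2+\frac1{4t}\Big)dt\leq Y(T)-Y(0)+\frac14\log T .
\]
So $\bar w(T)\geq-C-\frac14\log T$. By Jensen's inequality, $|S|\geq2\pi\int_1^\infty e^{2\bar w}dt=+\infty$, a contradiction.
\end{proof}

\begin{Corollary}\label{cor:compact}
Let $S_j$ be closed, two-sided stable minimal surfaces of bounded area, for metrics that converge smoothly on compact sets to a complete metric with $\Sc\geq0$ on $M$. For every compact $K$, the components of $S_j$ that meet $K$ are bounded in number, stay in a compact set, and subconverge smoothly to closed minimal surfaces.
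\end{Corollary}

\begin{proof}
By Schoen's estimate~\cite{Sch}, the second fundamental forms are locally bounded. So each such component has area bounded below, and any sequence of them, based at points of $K$, subconverges to a complete stable minimal immersion of finite area. The limit is compact by Lemma~\ref{lem:GL}, and hence the convergence is global.
\end{proof}

\section{Two examples}\label{app:examples}

For $i\geq3$, let $y_i=(4^i,0,0)$ and $a_i=1/(i\log^2i)$. Given $0<\sigma_i\leq a_i$, set
\[
 D_i=\big(|x-y_i|^2+\sigma_i^2\big)^{1/2},\qquad v=1+\sum_i\frac{a_i}{D_i},\qquad g=v^4g_{\R^3}.
\]
As $\sum a_i<+\infty$, the function $v$ is smooth and superharmonic, so $(\R^3,g)$ is admissible. The ball $B_i=\{|x-y_i|\leq a_i\}$ has $g$-perimeter at most $Ca_i^2$, and $g$-volume at least $a_i^6/(C\sigma_i^3)$. At each point, at most one $D_i$ is less than $1$. Hence $v^6\leq1+C\sum a_iD_i^{-1}+C\sum a_i^6D_i^{-6}$. Denoting the Euclidean volume by $|\cdot|_0$, we get
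\begin{equation}\label{eq:exvol}
 |\Omega|\leq|\Omega|_0+C|\Omega|_0^{2/3}+C\int_\Omega\sum_ia_i^6D_i^{-6}\,dx .
\end{equation}

\subsection*{The set $Z$ cannot be compact}
Take $\sigma_i^3=i^2a_i^6$. Then the last term of~\eqref{eq:exvol} is bounded, and $v\geq1$, so $\ma_\iso<+\infty$. However, $|B_i|/|\partial B_i|^{3/2}\to+\infty$. So no neighbourhood of infinity has a chart in which $g_{ab}\to\delta_{ab}$.

\subsection*{The equivalence fails for $p>2$}
Take $\sigma_i^3=ia_i^6$. The balls $B_i$ have finite total perimeter and infinite total volume. Adding many of them to a given region shows that $\ma_\iso=+\infty$.

Let $2<p<3$, $p'=p/(p-1)$ and $k=(3-p)/(p-1)=2p'-3$. Let $X_i$ be the smooth field, radial about $y_i$, with Euclidean divergence $a_i^6D_i^{-6}$. Then $|X_i|\leq Ci^{-1}D_i^{-2}$. We claim that $X=\sum X_i$ satisfies
\begin{equation}\label{eq:X}
 \int|X|^{p'}v^{-2k}dx<+\infty .
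\end{equation}
Since $v\geq\max\{1,a_i/D_i\}$, the contributions of the $X_i$ on the disjoint balls $\{|x-y_i|<1\}$ add up to at most
\[
 C\sum_ii^{-p'}\int_0^\infty s^{-k-1}\min\{1,s/a_i\}^{2k}ds=C\sum_ii^{p'-3}\log^{2k}i,
\]
which is finite because $p'<2$. The rest of $|X|$ is bounded by $C\sum i^{-1}\omega_i^2$, where $\omega_i=(1+|x-y_i|)^{-1}$. The sum $\sum\omega_i^\theta$ is bounded for every $\theta>0$. By H\"older's inequality, $(\sum i^{-1}\omega_i^2)^{p'}\leq C\sum i^{-p'}\omega_i^{(2-\theta/p)p'}$. This is integrable for small $\theta$, because $p'>3/2$. So~\eqref{eq:X} holds.

The $p$-energy of a function $\varphi$ for the metric $g$ is $\int|\nabla\varphi|^pv^{2(3-p)}dx$. If $\varphi\geq0$ is a test function for $\cp_p(\Omega)$, the last integral in~\eqref{eq:exvol} is at most $\int|\nabla\varphi||X|\,dx$. By H\"older's inequality and~\eqref{eq:X}, it is therefore at most $C\cp_p(\Omega)^{1/p}$. Since $v\geq1$, the Euclidean isocapacitary inequality gives $|\Omega|_0\leq\frac{4\pi}3r_p(\Omega)^3$. Thus
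\[
 |\Omega|\leq\frac{4\pi}3r_p(\Omega)^3+Cr_p(\Omega)^2+Cr_p(\Omega)^{(3-p)/p},
\]
and $\ma^{(p)}_\iso<+\infty$.

\begin{thebibliography}{99}
\small
\bibitem{AMO} V.~Agostiniani, L.~Mazzieri, F.~Oronzio, A Green's function proof of the positive mass theorem, \emph{Comm. Math. Phys.} \textbf{405} (2024).
\bibitem{BKN} S.~Bando, A.~Kasue, H.~Nakajima, On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth, \emph{Invent. Math.} \textbf{97} (1989).
\bibitem{Ben} L.~Benatti, The equivalence of isocapacitary notions of mass, arXiv:2511.11155.
\bibitem{BF} L.~Benatti, M.~Fogagnolo, An isoperimetric characterization of a new ADM-like mass for $C^0$-asymptotically flat manifolds, arXiv:2608.27103.
\bibitem{BFM23} L.~Benatti, M.~Fogagnolo, L.~Mazzieri, Nonlinear isocapacitary concepts of mass in 3-manifolds with nonnegative scalar curvature, \emph{SIGMA} \textbf{19} (2023), 091, arXiv:2305.01453.
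\bibitem{BFM25} L.~Benatti, M.~Fogagnolo, L.~Mazzieri, On the isoperimetric Riemannian Penrose inequality, \emph{Comm. Pure Appl. Math.} \textbf{78} (2025), arXiv:2212.10215.
\bibitem{Bray} H.~Bray, Proof of the Riemannian Penrose inequality using the positive mass theorem, \emph{J. Differential Geom.} \textbf{59} (2001).
\bibitem{BKKS} H.~Bray, D.~Kazaras, M.~Khuri, D.~Stern, Harmonic functions and the mass of 3-dimensional asymptotically flat Riemannian manifolds, \emph{J. Geom. Anal.} \textbf{32} (2022).
\bibitem{BM} H.~Brezis, F.~Merle, Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions, \emph{Comm. Partial Differential Equations} \textbf{16} (1991).
\bibitem{BMuA} G.~Bunting, A.~Masood-ul-Alam, Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time, \emph{Gen. Relativity Gravitation} \textbf{19} (1987).
\bibitem{CL} W.~Chen, C.~Li, Classification of solutions of some nonlinear elliptic equations, \emph{Duke Math. J.} \textbf{63} (1991).
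\bibitem{CESY} O.~Chodosh, M.~Eichmair, Y.~Shi, H.~Yu, Isoperimetry, scalar curvature, and mass in asymptotically flat Riemannian 3-manifolds, \emph{Comm. Pure Appl. Math.} \textbf{74} (2021).
\bibitem{ChL} O.~Chodosh, C.~Li, Stable anisotropic minimal hypersurfaces in $\mathbf R^4$, \emph{Forum Math. Pi} \textbf{11} (2023), arXiv:2206.06394.
\bibitem{DS} C.~Dong, A.~Song, Stability of Euclidean 3-space for the positive mass theorem, \emph{Invent. Math.} \textbf{239} (2025).
\bibitem{FC} D.~Fischer-Colbrie, On complete minimal surfaces with finite Morse index in three manifolds, \emph{Invent. Math.} \textbf{82} (1985).
\bibitem{FGP} M.~Fogagnolo, G.~Gatti, A.~Pluda, Scalar curvature, inverse mean curvature flow for continuous metrics and applications, arXiv:2612.04138.
\bibitem{Gro} M.~Gromov, Four lectures on scalar curvature, arXiv:1908.10612.
\bibitem{GL} M.~Gromov, H.\,B.~Lawson, Positive scalar curvature and the Dirac operator on complete Riemannian manifolds, \emph{Publ. Math. IH\'ES} \textbf{58} (1983).
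\bibitem{Her} J.~Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, \emph{C. R. Acad. Sci. Paris} \textbf{270} (1970).
\bibitem{Hui} G.~Huisken, An isoperimetric concept for mass and quasilocal mass, \emph{Oberwolfach Rep.} \textbf{3} (2006).
\bibitem{HI} G.~Huisken, T.~Ilmanen, The inverse mean curvature flow and the Riemannian Penrose inequality, \emph{J. Differential Geom.} \textbf{59} (2001).
\bibitem{Jau} J.~Jauregui, ADM mass and the capacity-volume deficit at infinity, \emph{Comm. Anal. Geom.} \textbf{31} (2023).
\bibitem{JL} J.~Jauregui, D.~Lee, Lower semicontinuity of mass under $C^0$ convergence and Huisken's isoperimetric mass, \emph{J. Reine Angew. Math.} \textbf{756} (2019).
\bibitem{Mag} F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem{MY} L.~Mazurowski, X.~Yao, A positive mass theorem for continuous metrics, arXiv:2606.19123.
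\bibitem{Maz} V.~Maz'ya, \emph{Sobolev spaces}, 2nd ed., Springer, 2011.
\bibitem{MM} S.~McCormick, P.~Miao, On a Penrose-like inequality in dimensions less than eight, \emph{Int. Math. Res. Not.} (2019).
\bibitem{Miao} P.~Miao, Positive mass theorem on manifolds admitting corners along a hypersurface, \emph{Adv. Theor. Math. Phys.} \textbf{6} (2002).
\bibitem{MW} O.~Munteanu, J.~Wang, Comparison theorems for 3D manifolds with scalar curvature bound, \emph{Int. Math. Res. Not.} (2023).
\bibitem{PT} T.~Parker, C.~Taubes, On Witten's proof of the positive energy theorem, \emph{Comm. Math. Phys.} \textbf{84} (1982).
\bibitem{Sch} R.~Schoen, Estimates for stable minimal surfaces in three-dimensional manifolds, in \emph{Seminar on minimal submanifolds}, Ann. of Math. Stud. 103, 1983.
\bibitem{SY} R.~Schoen, S.-T.~Yau, On the proof of the positive mass conjecture in general relativity, \emph{Comm. Math. Phys.} \textbf{65} (1979).
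\bibitem{Wit} E.~Witten, A new proof of the positive energy theorem, \emph{Comm. Math. Phys.} \textbf{80} (1981).
\bibitem{Wiy} D.~Wiygul, The Bartnik--Bray outer mass of small metric spheres in time-symmetric 3-slices, arXiv:1609.09460.
\bibitem{Xu} K.~Xu, Isoperimetry and the properness of weak inverse mean curvature flow, \emph{Calc. Var. Partial Differential Equations} \textbf{63} (2024).
\bibitem{Zhu} J.~Zhu, Width estimate and doubly warped product, \emph{Trans. Amer. Math. Soc.} \textbf{374} (2021).
\end{thebibliography}

\end{document}
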